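\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{icor}[subsection]{Corollary}
\newtheorem{iquestion}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
\newcommand{\gM}{\mathfrak M}\newcommand{\gN}{\mathfrak N}
\newcommand{\gL}{\mathfrak L}\newcommand{\gS}{\mathfrak S}
\newcommand{\be}{\mathbf e}\newcommand{\bv}{\mathbf v}
\newcommand{\rhobar}{\overline\rho}\newcommand{\Ainf}{A_{\mathrm{inf}}}
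\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\pos}{pos}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\diag}{diag}

\title[Crystalline lifts over ramified fields]{Crystalline lifts of semisimple mod $p$ Galois representations over ramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be odd and let $K/\Q_p$ be a finite extension of ramification index at least $4$. We determine the Serre weights in which a semisimple mod $p$ representation of $\Gal_K$ has a crystalline lift, in every dimension and with no genericity hypothesis. For these fields this proves the analogue of the local part of a conjecture of Bhatt--Gee--Kisin, and two local predictions of Gee--Herzig--Savitt for semisimple representations. The lifts are built from generic modifications, at three points, of a vector bundle on the projective line.
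\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsubsection*{The main theorem}
Let $p$ be an odd prime, and let $K/\Q_p$ be finite, with residue field $k$ of degree $f$, ramification index $e$, uniformizer $\pi$ and inertia group $I_K$. The Serre weights of a semisimple representation $\rhobar:\Gal_K\to\GL_n(\Fpbar)$ are conjecturally read off from the Hodge--Tate weights of its crystalline lifts \cite[\S5]{GHS}.

The relevant Hodge types are the following. Index the embeddings $\bar\kappa_j:k\to\Fpbar$ by $j\in\Z/f$, so that $\bar\kappa_j^p=\bar\kappa_{j-1}$. Let $\Sigma_j$ be the set of $e$ embeddings $K\to\overline\Q_p$ above $\bar\kappa_j$, and choose $\kappa_j\in\Sigma_j$. Put $\eta=(n-1,\dots,1,0)$. Given a tuple $\lambda=(\lambda_j)_j$ of non-increasing elements of $\Z^n$, let $\mu(\lambda)$ be the Hodge type with weights $\lambda_j$ at $\kappa_j$ and weights $\eta$ at all other embeddings. As in \cite{BGK}, the cyclotomic character has weight $-1$. Serre weights correspond to those $\lambda$ whose \emph{gaps} $\lambda_{j,i}-\lambda_{j,i+1}$ lie in $[1,p]$.

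\begin{iquestion}\label{q}
Which semisimple $\rhobar$ have a crystalline lift of Hodge type $\mu(\lambda)$?
\end{iquestion}

For $e=1$, Bhatt, Gee and Kisin found a necessary condition in terms of the strong linkage order $\uparrow$, and conjectured that for Serre weights it is sufficient \cite[Thm.~1.2, Conj.~1.6]{BGK}. We answer the question for all Serre weights when $e\ge4$.

\begin{ithm}\label{main}
Suppose that $e\ge4$ and that the gaps of $\lambda$ lie in $[0,(e-2)p]$. A semisimple $\rhobar:\Gal_K\to\GL_n(\Fpbar)$ has a crystalline lift of Hodge type $\mu(\lambda)$ if and only if there are $\lambda'_j,\nu_j\in\Z^n$ and $w_j\in S_n$ such that
\[
\lambda'_j\uparrow\lambda_j,\qquad \nu_j\le(e-1)\eta,\qquad \rhobar|_{I_K}\simeq\tau(\lambda'+\nu,w).
\]
\end{ithm}

Here $\le$ is the dominance order; both it and $\uparrow$ are applied after rearranging tuples in non-increasing order (see \S\ref{orders}). To define $\tau(\zeta,w)$ for $\zeta_j\in\Z^n$, let $\theta_j\in\Z_{(p)}^n$ be the unique solution of
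\[
p\,w_j\theta_{j-1}=\theta_j+\zeta_j\qquad(j\in\Z/f).
\]
For $s\in\Z_{(p)}$, let $\chi_s$ be the reduction of the character $g\mapsto g(\pi^s)/\pi^s$ of $I_K$, valued in $\Fpbar$ through an extension of $\bar\kappa_0$. Then $\tau(\zeta,w)=\bigoplus_i\chi_{-\theta_{0,i}}$.

For example, take $f=1$, $n=3$ and $w=1$, write $\omega=\chi_{1/(p-1)}$, and suppose that $\lambda_1-\lambda_3>p$. With $\lambda'=(\lambda_3+p,\lambda_2,\lambda_1-p)$ and $\nu=(e-1)\eta$, the theorem gives a lift of any sum of characters whose restriction to inertia is
\[
\omega^{-(\lambda_3+2e-1)}\oplus\omega^{-(\lambda_2+e-1)}\oplus\omega^{-(\lambda_1-1)}.
\]
For large $p$ and generic $\lambda$, no such lift is a sum of characters.

\subsubsection*{Serre weights}
Gee, Herzig and Savitt attach to $\rhobar$ sets of weights $W^\exists_{\mathrm{cris}}(\rhobar)$ and $W^\forall_{\mathrm{cris}}(\rhobar)$, by asking for a lift for some, respectively every, choice of the $\kappa_j$. They conjecture that these agree, and expect the weights to depend only on $\rhobar|_{I_K}$ \cite[\S1.6, \S5]{GHS}. Let $W^{\mathrm{explicit}}(\rhobar)$ be the set of Serre weights satisfying the condition of Theorem~\ref{main}.

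\begin{icor}\label{cor}
If $e\ge4$ and $\rhobar$ is semisimple, then
\[
W^\exists_{\mathrm{cris}}(\rhobar)=W^\forall_{\mathrm{cris}}(\rhobar)=W^{\mathrm{explicit}}(\rhobar).
\]
In particular these sets depend only on $\rhobar|_{I_K}$.
\end{icor}

There is no condition relating $p$ and $n$, and $K$ may be wildly ramified. For $n=2$ the explicit set is that of Schein \cite{Schein}, and the equality is known for every $e$ by Gee--Liu--Savitt \cite{GLS}. In higher dimension, Le--Le Hung--Levin--Morra \cite{LLLM2} proposed a weight set for generic tame $\rhobar$ over ramified fields, and proved weight elimination and the modularity of extremal weights; their genericity conditions force $p$ to be large compared with $e$ and $n$. For unramified $K$, see \cite{LLLM1} for sufficiently generic $\rhobar$, and \cite{BLL} for $n=3$.

We do not prove that the weights in Corollary~\ref{cor} are modular. Nor do we construct lifts when $e\le3$, so the original conjecture of \cite{BGK}, which concerns $e=1$, is not settled here.

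\subsubsection*{Breuil--Kisin modules}
The necessity in Theorem~\ref{main} is a special case of Theorem~\ref{nec}, which holds for every $K$ and every Hodge type. If $\gM$ is the Breuil--Kisin module of a crystalline lattice, we consider the modification $\gN$ of $\varphi^*\gM$ which sees only the weights at the $\kappa_j$. The Galois action yields an operator which behaves like $d/du$, preserves $\varphi^*\gM$, and has a logarithmic pole on $\gN$. Counting with modules over the Weyl algebra then produces the order $\uparrow$.

This count is adapted from \cite[\S4.10]{BGK}, where it is attributed to Lurie; see \cite{GL} for related operators. We apply it twice, first to reduction modulo $p$ and then to the passage to initial lattices. The latter replaces the degeneration of Chen--Nie \cite{CN} used in \cite{BGK}. For $e=1$ this recovers \cite[Thm.~1.2]{BGK} without prismatic methods.

\subsubsection*{Bundles on the projective line}
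For sufficiency we write down a filtered $\varphi$-module. On an annulus around $|u|=|\pi|$, Kisin's bundle attached to it is the modification of a trivial bundle along the Hodge flags at the points $\kappa(\pi)$. After rescaling $u$, it becomes a bundle on $\mathbf P^1$, to which we give rational parabolic weights $a_j$ at $0$ and $p\,w_ja_{j-1}$ at $\infty$. If a certain determinant is a unit for each of the $n$ lattices in the resulting chain, then the filtered $\varphi$-module is weakly admissible, and the $a_j$ determine the inertial type of its reduction.

The hypothesis $e\ge4$ provides three points with weights $\eta$. Theorem~\ref{gp} shows, in any characteristic, that generic flags at three such points make a determinant nonzero as soon as the evident dominance inequalities hold. Proposition~\ref{comb} finds $a_j$ for which they hold for all $n$ lattices. We can then treat the lattices one at a time and intersect the resulting open sets, a device used for affine Springer fibres in \cite{BA}.

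\subsection{A brief guide to the paper}
Section~\ref{s2} proves necessity. Sections~\ref{s3} and~\ref{s4} contain the combinatorics and the geometry just described, and are independent of each other. Section~\ref{s5} constructs the lifts, and Section~\ref{s6} deduces Corollary~\ref{cor}.

Throughout, $F/\Q_p$ is a finite coefficient field, enlarged whenever necessary, with ring of integers $\cO$ and residue field $\F$. We identify $w\in S_n$ with the matrix taking $\be_i$ to $\be_{w(i)}$, and write $|x|$ for the sum of the entries of a tuple $x$.

\section{Constraints on the reduction}\label{s2}
In this section $e$ is arbitrary.

\subsection{Two orders}\label{orders}
For $x\in\R^n$, let $x^+$ be its non-increasing rearrangement. Write $x\le y$ if $|x|=|y|$ and each partial sum of $x^+$ is at most that of $y^+$; equivalently, $x$ lies in the convex hull of $S_ny$. Transferring from a larger entry to a smaller one an amount at most their difference decreases a tuple in this order.

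For $\lambda',\lambda\in\Z^n$, write $\lambda'\uparrow\lambda$ if a rearrangement of $\lambda$ is obtained from $\lambda'$ by a sequence of moves which replace two entries as follows:
\begin{equation}\label{move}
\{b+mp,\ b+h\}\longmapsto\{b+h+mp,\ b\}\qquad(b\in\Z,\ h,m\ge1).
\end{equation}
On non-increasing tuples this is the order of \cite[\S2.3]{BGK}. It is shown in \cite[\S4.10]{BGK} that such a sequence exists whenever
\begin{equation}\label{num}
\textstyle\sum_a q^{\lambda_a}-\sum_a q^{\lambda'_a}\in(1-q)(1-q^p)\,\Z_{\ge0}[q^{\pm1}].
\end{equation}
Put $N_i(\lambda)=\sum_a\max(i-\lambda_a,0)$.

\begin{lem}\label{weyl}
Let $T=\bigoplus_iT^i$ be a finite-dimensional graded $\F$-vector space with $\dim T^i=N_i(\lambda)-N_i(\lambda')$ for all $i$. Then $\lambda'\le\lambda$. If $T$ has endomorphisms $u,\nabla$ of degrees $1,-1$ with $[\nabla,u]=1$, then $\lambda'\uparrow\lambda$.
\end{lem}
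\begin{proof}
The first claim is the usual criterion for dominance. For the second, let $v\ne0$ have least degree, so that $\nabla v=0$, and let $m$ be minimal with $u^mv=0$. Then $mu^{m-1}v=\nabla u^mv=0$, so $p\mid m$. The span of the $u^iv$ is stable under both operators. Passing to the quotient and inducting, we see that $\sum\dim T^iq^i$ lies in $(1+\dots+q^{p-1})\Z_{\ge0}[q^{\pm1}]$. Since $\sum_iN_i(\lambda)q^i=q(1-q)^{-2}\sum_aq^{\lambda_a}$, this gives \eqref{num}.
\end{proof}

For $\F[[u]]$-lattices $L,L'$ in the same space, write $\pos(L,L')=\lambda$ if $L'$ has a basis $(m_a)$ such that $(u^{\lambda_a}m_a)$ is a basis of $L$. Then
\begin{equation}\label{dim}
\dim L/(L\cap u^iL')=N_i(\lambda).
\end{equation}

\subsection{Graded $\varphi$-modules}\label{graded}
Fix a system $\pi^\flat$ of $p$-power roots of $\pi$, generating $K_\infty/K$. Fontaine's covariant functor $T$ identifies representations of $\Gal_{K_\infty}$ over $\F$ with \'etale $\varphi$-modules $M=\bigoplus_jM_j$. Here $M_j$ is an $\F((u))$-vector space, and $\varphi:M_{j-1}\to M_j$ is semilinear for $u\mapsto u^p$. Restriction identifies the tame representations of $\Gal_K$ and $\Gal_{K_\infty}$, and semisimple representations are tame.

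Suppose that we are given bases $(m_{j,i})_i$ of the $M_j$ and degrees $\theta_{j,i}\in\Z_{(p)}$. Give $u$ degree $1$, and let $M_{j,s}$ be the $\F$-span of the \emph{monomials} $u^hm_{j,i}$ of degree $s$. We call $M$ \emph{graded} if $\varphi(M_{j-1,s})=M_{j,ps}$ for all $j,s$. In that case the $\bar k$-span of the spaces $u^{-s}M_{j,s}$ is $\varphi$-stable, and by Lang's theorem it equals $T(M)\otimes_{\F_p}\bar k$. Hence $T(M)$ is tame, and its restriction to inertia is $\bigoplus_i\chi_{-\theta_{0,i}}$.

The module with Frobenius matrices $u^{\zeta_j}w_j$ is graded, and gives $\tau(\zeta,w)$. Every semisimple $\rhobar$ comes from a graded module, since irreducible representations are induced from characters of unramified extensions.

Multiplication by $u$ identifies the $M_{j,s}$, for $s$ in a class $\bar s$ modulo $\Z$, with a single space $V_{j,\bar s}$. The map $(j-1,\bar s)\mapsto(j,p\bar s)$ permutes the indices of the nonzero $V_{j,\bar s}$. Composing $\varphi$ around an orbit gives an automorphism, which we call its \emph{return map}. The classes of the degrees and the characteristic polynomials of the return maps determine $T(M)^{\mathrm{ss}}$, with one irreducible constituent for each eigenvalue. Twisting a constituent by an unramified character multiplies its eigenvalue by a nonzero power of the value of that character on Frobenius.

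The \emph{cycles} of $w$ are the orbits of $(j-1,i)\mapsto(j,w_j(i))$. We call $(\zeta,w)$ \emph{primitive} if $\theta_{j,i}-\theta_{j,i'}\notin\Z$ whenever $(j,i)\neq(j,i')$ lie in one cycle.

\begin{lem}\label{initial}
Let $M$ be graded, let $\gM_j,\gN_j\subset M_j$ be lattices, and let $\gL_j$ be the lattice generated by $\varphi(\gM_{j-1})$. Suppose that each $M_j$ has a continuous $\F$-linear operator $\nabla$ such that
\begin{enumerate}
\item $\nabla m\in(s+u\F[[u]])\,u^{-1}m$ for $m\in M_{j,s}$;
\item $\nabla\gL_j\subset\gL_j$, and $\nabla(u^i\gN_j)\subset u^{i-1}\gN_j$ for all $i$.
\end{enumerate}
Then $T(M)|_{I_K}\simeq\tau(\lambda'+\nu,w)$ for a primitive pair $(\lambda'+\nu,w)$ with $\lambda'_j\uparrow\pos(\gL_j,\gN_j)$ and $\nu_j\le\pos(\gN_j,\gM_j)$.
\end{lem}
\begin{proof}
Triangularizing the return maps gives complete flags in the $V_{j,\bar s}$ which are respected by $\varphi$. Choose homogeneous bases adapted to them. The \emph{initial monomial} of a nonzero element of $M_j$ is, among the monomials of least degree occurring in it, the one which comes last in the flag. For a lattice $L$, let $\ini(L)$ be the lattice generated by the initial monomials of its elements. Passing to initial lattices preserves colengths.

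Rescale the bases by powers of $u$ so that they generate the $\ini(\gM_j)$. The initial monomials of the $\varphi(m_{j-1,i})$ define matrices $u^{\zeta_j}w_j$, with $T(M)|_{I_K}\simeq\tau(\zeta,w)$. This pair is primitive, because $\varphi$ preserves position in the flags. The initial monomial of $\varphi(m)$ is obtained from that of $m$ by these matrices, so $\ini(\gL_j)$ has basis $u^{\zeta_{j,i}}m_{j,i}$. Let $\ini(\gN_j)$ have basis $u^{\nu_{j,i}}m_{j,i}$, and put $\lambda'=\zeta-\nu$.

For two lattices $L,L'$, set
\[
T^i=\bigl(\ini(L)\cap u^i\ini(L')\bigr)\big/\ini(L\cap u^iL').
\]
This vanishes for $|i|$ large. Taking $(L,L')=(\gN_j,\gM_j)$, equation \eqref{dim} and Lemma~\ref{weyl} give $\nu_j\le\pos(\gN_j,\gM_j)$.

Now take $(L,L')=(\gL_j,\gN_j)$, and let $\nabla_0$ act on $M_{j,s}$ as $su^{-1}$. By (1), if $\nabla$ maps one lattice into another, then $\nabla_0$ does the same for their initial lattices. By (2), $\nabla_0$ therefore induces maps $T^i\to T^{i-1}$. As $[\nabla_0,u]=1$, Lemma~\ref{weyl} gives $\lambda'_j\uparrow\pos(\gL_j,\gN_j)$.
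\end{proof}

\subsection{Breuil--Kisin modules}
\begin{thm}\label{nec}
Let $\rho:\Gal_K\to\GL_n(\cO)$ be crystalline, with Hodge--Tate weights $(\mu_\kappa)_\kappa$ listed in non-increasing order. Then $\rhobar^{\mathrm{ss}}|_{I_K}\simeq\tau(\lambda'+\nu,w)$ for some $w$ and some
\[
\lambda'_j\uparrow\mu_{\kappa_j},\qquad \nu_j\le\textstyle\sum_{\kappa\in\Sigma_j\setminus\{\kappa_j\}}\mu_\kappa.
\]
\end{thm}
\begin{proof}
Twisting by a crystalline character adds constants to the $\mu_\kappa$, $\lambda'_j$ and $\nu_j$, so we may assume that the weights are non-negative. After enlarging $F$ and changing the lattice, we may assume that $\rhobar$ is semisimple.

Let $\gM=\bigoplus\gM_j$ be the Breuil--Kisin module of $\rho$ over $\gS=W(k)[[u]]$ \cite{Kisin}, and let $E$ be the Eisenstein polynomial of $\pi$. Each $\gM_j$ is free over $\cO[[u]]$. The submodule $\gL_j$ generated by $\varphi(\gM_{j-1})$ has elementary divisors $(u-\kappa(\pi))^{\mu_\kappa}$ at $\kappa(\pi)$ for $\kappa\in\Sigma_j$, and agrees with $\gM_j$ at the other primes of height one.

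Fix $j$, put $x=u-\kappa_j(\pi)$, and set $\gN_j=\gM_j\cap\gL_j[1/x]$. This module is reflexive, hence free. It agrees with $\gM_j$ at $(x)$, and with $\gL_j$ at every other prime of height one. Bars will denote reduction to $\F$. The divisibility of the minors of the inclusion $\gN_j\subset\gM_j$ shows that
\[
\pos(\overline\gN_j,\overline\gM_j)\le\textstyle\sum_{\kappa\in\Sigma_j\setminus\{\kappa_j\}}\mu_\kappa.
\]
It remains to construct an operator as in Lemma~\ref{initial}, and to show that $\pos(\overline\gL_j,\overline\gN_j)\uparrow\mu_{\kappa_j}$.

\emph{The operator.} Choose $\gamma$ in the wild inertia group which moves $\pi^{1/p}$. Then $\varepsilon=\gamma(\pi^\flat)/\pi^\flat$ generates $\Z_p(1)$. Embed $\gS$ in $\Ainf$ by $u\mapsto[\pi^\flat]$. The group $\Gal_K$ acts on $\gM\otimes_\gS\Ainf$, commuting with $\varphi$, and since $\rho$ is crystalline we have
\begin{equation}\label{crys}
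(\gamma-1)\gM\subset u\,\varphi^{-1}([\varepsilon]-1)\,\gM\otimes_\gS\Ainf;
\end{equation}
see \cite[Prop.~7.1.10]{Gao} or \cite[\S16]{Bar}. Recall that $[\varepsilon]-1$ is a unit times $E\,\varphi^{-1}([\varepsilon]-1)$. Put
\[
\partial=\frac{\gamma-1}{u([\varepsilon]-1)}.
\]
Then $\partial(xm)=x\partial m+\gamma m$, and $\gamma(x)/x$ is a unit.

By \eqref{crys}, $\partial\gM_j\subset E^{-1}\gM_j\otimes\Ainf$. Applying $\varphi$ to \eqref{crys}, and using $\partial\gS\subset\Ainf$, gives $\partial\gL_j\subset\gL_j\otimes\Ainf$. It follows that for all $i\in\Z$, $\partial$ maps $x^i\gM_j$ into $x^iE^{-1}\gM_j\otimes\Ainf$, and $x^i\gL_j$ into $x^{i-1}\gL_j\otimes\Ainf$.

The $\gS$-module $\Ainf$ is the $(p,u)$-completion of a free module having $1$ in a basis. So there is an $\gS$-linear retraction $\pr:\Ainf\to\gS$. For any $b\in\Ainf$, the operator $\pr\circ\,b\partial$ on $\gM_j[1/E]$ preserves $\gL_j$. It also maps $x^i\gN_j$ into
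\[
x^iE^{-1}\gM_j\cap\gL_j[1/x]=x^{i-1}\gN_j.
\]
Let $\nabla=\pr\circ\,\partial$. We have $[\nabla,x]=1+S$, where $S=\pr\circ(\gamma-1)$ is $uE$ times an operator $\pr\circ\,b\partial$. Thus
\begin{equation}\label{S}
S\gL_j\subset u\gL_j,\qquad S(x^i\gN_j)\subset ux^i\gN_j.
\end{equation}

Now $M=\overline\gM[1/u]$ is graded. Wild inertia fixes $u^{-s}M_{j,s}$, so $\gamma$ acts on $M_{j,s}$ by $\varepsilon^s$. As $\varepsilon-1$ has $u$-adic valuation $ep/(p-1)>1$, we have $(\varepsilon^s-1)/(\varepsilon-1)\equiv s\pmod u$. So the reduction of $\nabla$ satisfies both conditions of Lemma~\ref{initial}.

\emph{The relative position.} Put $\Phi^i=\gL_j\cap x^i\gN_j$ and $\Psi^i=\overline\gL_j\cap u^i\overline\gN_j$. The $\cO$-module $\gL_j/\Phi^i$ is free of rank $N_i(\mu_{\kappa_j})$. Hence $\overline\Phi{}^i\subset\Psi^i$, and by \eqref{dim} the quotient $T^i$ has dimension
\[
N_i(\mu_{\kappa_j})-N_i(\pos(\overline\gL_j,\overline\gN_j)).
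\]
It vanishes for $|i|$ large, by comparing determinants. The operators $u$ and $\nabla$ act on $T=\bigoplus T^i$, and respect the finite filtration whose $h$-th step in $T^i$ is the image of $\Psi^{i+h}$. By \eqref{S}, $S\Psi^i\subset\Psi^{i+1}$. So $[\nabla,u]=1$ on the associated graded, to which Lemma~\ref{weyl} applies.
\end{proof}

\section{The parabolic weights}\label{s3}
From now on $\lambda$ is as in Theorem~\ref{main}, and $r=e-1\ge3$. Thus the gaps of $\lambda$ are at most $(r-1)p$.

\subsection{A criterion for dominance}
The following is a form of \cite[Prop.~9]{CKM}.

\begin{lem}\label{ckm}
Let $t>0$ and $\beta\in\R^n$. Suppose that $\sum_{a\le i}\beta_a\le t\sum_{a\le i}\eta_a$ for all $i$, with equality for $i=n$, and that $\beta_i-\beta_{i+1}\ge-t$ for all $i<n$. Then $\beta\le t\eta$.
\end{lem}
\begin{proof}
The hypotheses define a polytope in an $(n-1)$-dimensional space, so we may assume that $\beta$ is a vertex. Equality in the $i$-th partial sum forces $\beta_i\ge t\eta_i$ and $\beta_{i+1}\le t\eta_{i+1}$. So at most one of the two $i$-th inequalities is an equality, and at a vertex exactly one is. Thus $\beta$ is obtained from $t\eta$ by reversing some consecutive blocks.
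\end{proof}

\subsection{Choosing the weights}\label{choose}
Fix a primitive pair $(\lambda'+\nu,w)$ with $\lambda'_j\uparrow\lambda_j$ and $\nu_j\le r\eta$. Let $\theta_j$ be as in the introduction, with common denominator $N$. To break ties, choose $\epsilon_j\in(0,1/N)^n$ so that $\epsilon_{j,i}$ is constant on each cycle of $w$, with different values on different cycles. For a tuple $a=(a_j)$ with $a_j\in\theta_j+\Z^n$, put
\[
x_j=p\,w_ja_{j-1}+\epsilon_j,\qquad y_j=a_j+\epsilon_j.
\]
Then $x_j-y_j\in\Z^n$, and the entries of $y_j$ are distinct modulo $\Z$. Moreover, for $i\ne i'$ and $m\in\Z$,
\begin{equation}\label{sign}
x_{j,w_j(i)}-x_{j,w_j(i')}>mp\iff y_{j-1,i}-y_{j-1,i'}>m.
\end{equation}
For $c\in\R$, the expression $\fl{x-c}$ is taken entry by entry.

\begin{prop}\label{comb}
There exist $a_j\in\theta_j+\Z^n$, permutations $\sigma_j$, rearrangements $\ell_{j,0}$ of $\lambda_j$, and rearrangements $\ell_{j,1},\dots,\ell_{j,e-4}$ of $\eta$, such that for all $j$ and all $c\in\R$,
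\[
\beta_j(c):=\fl{x_j-c}-\fl{\sigma_jy_j-c}-\sum_{h=0}^{e-4}\ell_{j,h}\ \le\ 3\eta.
\]
\end{prop}

For real $x,y$, the integer $\fl{x-c}-\fl{y-c}$ is $\fl{x-y}$ or $\fl{x-y}+1$. So for fixed $j$, all the $\beta_j(c)$ lie in a single translate of $\{0,1\}^n$.

\begin{proof}
Call a pair of tuples $(a,\ell)$, with $\ell_j\in\Z^n$, \emph{admissible} if
\begin{equation}\label{adm}
\fl{x_j-c}-\ell_j\le\fl{y_j-c}^++r\eta\qquad\text{for all }j,c.
\end{equation}
The pair $(\theta,\lambda')$ is admissible, since for it the left side is $\fl{y_j-c}+\nu_j$.

\emph{Step 1: raising $\lambda'$ to $\lambda$.} Let $(a,\ell)$ be admissible, and suppose that $\ell_j$ has entries $b+mp$ and $b+h$ in positions $w_j(i)$ and $w_j(i')$. We perform the move \eqref{move} while preserving admissibility.

If the conditions \eqref{sign} hold, keep $a$, and replace these entries by $b+h+mp$ and $b$ respectively. The corresponding entries on the left of \eqref{adm} differed by at least $h$, and we have transferred $h$ from the larger to the smaller.

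Otherwise, replace them by $b$ and $b+h+mp$ respectively, and add $m(\be_{i'}-\be_i)$ to $a_{j-1}$. The left side of \eqref{adm} does not change. The entries $A,A'$ of $\fl{y_{j-1}-c}$ in positions $i,i'$ satisfy $A-A'\le m$, and they become $A-m,A'+m$. So the right side for $j-1$ can only increase.

Hence there are admissible pairs in which each $\ell_j$ is a rearrangement of $\lambda_j$. Choose one with $\sum a_{j,i}^2$ minimal. We may assume that the entries of $\ell_j$ are ordered in the same way as those of $x_j$, since sorting them decreases the left side of \eqref{adm}.

\emph{Step 2: subtracting $\fl{y_j-c}$.} Fix $j$. Number the coordinates so that $x_j-\ell_j$ is decreasing, choose $\sigma_j$ so that $y=\sigma_jy_j$ is decreasing, and put
\[
\beta(c)=\fl{x_j-c}-\ell_j-\fl{y-c}.
\]
Condition \eqref{adm} says that the partial sums of $\beta(c)$ are at most those of $r\eta$, with equal totals. We claim that $\beta_i(c)-\beta_{i+1}(c)\ge-r$ for all $i,c$.

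This is clear if $y_i-y_{i+1}<r$. Suppose next that the $i$-th partial sum inequality is an equality for some $c'$. Then $\beta_i(c')-\beta_{i+1}(c')\ge r$. Each entry varies by at most $1$ with $c$, so the claim follows.

In the remaining case $y_i-y_{i+1}>r$, and the $i$-th inequality is strict for every $c$. Move the two corresponding entries of $a_j$ towards each other by $1$ each. This decreases $\sum a_{j,i}^2$ and preserves the ordering of $y_j$. On the right of \eqref{adm} for $j$, it lowers the $i$-th partial sum by $1$ and changes no other.

By \eqref{sign}, the two affected entries of $x_{j+1}$ are adjacent in size and differ by more than $rp$. The corresponding entries of $\ell_{j+1}$ thus differ by at most $(r-1)p$. So on the left of \eqref{adm} for $j+1$, we transfer $p$ between entries which differed by at least $p$. The new pair is therefore admissible, also when $f=1$. This contradicts minimality, and proves the claim. Lemma~\ref{ckm} now gives $\beta(c)\le r\eta$ for all $c$. Take $\ell_{j,0}=\ell_j$.

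\emph{Step 3: removing copies of $\eta$.} Suppose that $t\ge4$, and that a family of vectors $\beta(c)\le t\eta$ lies in $m+\{0,1\}^n$. Number the coordinates so that $m$ is non-increasing. The partial sums of $\beta(c)-\eta$ are at most those of $(t-1)\eta$, and its consecutive differences are at least $-2$. By Lemma~\ref{ckm}, $\beta(c)-\eta\le(t-1)\eta$ for every $c$. Applying this for $t=r,\dots,4$ gives the remaining $\ell_{j,h}$.
\end{proof}

\section{Generic modifications at three points}\label{s4}
\subsection{The statement}\label{setup}
Let $\Bbbk$ be an algebraically closed field of any characteristic. Let $z_1,z_2,z_3\in\Bbbk$ be distinct, put $t_l=z-z_l$, and fix diagonal matrices $\Xi_l\in\GL_n(\Bbbk[[t_l]])$. For $g=(g_1,g_2,g_3)\in\GL_n(\Bbbk)^3$, set
\[
F_l=\Xi_l\,g_l\,\diag(1,t_l,\dots,t_l^{n-1}).
\]
Let $\Lambda_g\subset\Bbbk[z]^n$ consist of the vectors lying in $F_l\,\Bbbk[[t_l]]^n$ for $l=1,2,3$. It has colength $3|\eta|$.

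For $d\in\Z_{\ge0}^n$ with $|d|=3|\eta|$, let $\cU_d\subset\GL_n^3$ be the open set where $\Lambda_g$ is complementary to $\{f:\deg f_i<d_i\text{ for all }i\}$. This is equivalent to $\Lambda_g$ having a basis matrix of the form
\begin{equation}\label{normal}
P=z^d(1+P_1z^{-1}+P_2z^{-2}+\cdots).
\end{equation}
Indeed, the $i$-th column of $P$ must be the projection of $z^{d_i}\be_i$ to $\Lambda_g$, and $\det P$ is monic of degree $|d|$. The matrix $P$ is unique, and depends algebraically on $g\in\cU_d$.

\begin{thm}\label{gp}
If $d\le3\eta$, then $\cU_d$ is nonempty.
\end{thm}

\subsection{Moving one flag}
Suppose that $\cU_d$ is nonempty, and work over its function field. The matrix $C_l=P^{-1}F_l$ is invertible at $z_l$. Let $\bv_{l,0},\dots,\bv_{l,n-1}$ be the columns of $C_l(z_l)$, and let $(\bv^*_{l,a})_a$ be the dual basis.

For $0\le a\le n-2$, let $\partial_{l,a}$ be the vector field which adds column $a+1$ of $g_l$ to column $a$, the columns being numbered from $0$. If $h^2=0$, the corresponding first order deformation multiplies $F_l$ on the right by $1+hE_{a+1,a}/t_l$. Put $J=\bv_{l,a+1}\otimes\bv^*_{l,a}$. Then $P(1+hJ/t_l)$ is a basis of the deformed lattice, and has the form \eqref{normal}. By uniqueness, for $m\ne l$,
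\begin{equation}\label{deriv}
\partial_{l,a}P=\frac{PJ}{t_l},\qquad \partial_{l,a}P_1=J,\qquad
\partial_{l,a}\bv^*_{m,b}=\frac{\bv^*_{m,b}J}{z_m-z_l}.
\end{equation}

\begin{lem}\label{threshold}
For each $i$ there is an integer $\alpha$ with $0\le3\alpha\le d_i$ such that, for each $l$, we have $\bv^*_{l,a}(\be_i)=0$ if and only if $a<\alpha$.
\end{lem}
\begin{proof}
Let $A_l=\{a:\bv^*_{l,a}(\be_i)=0\}$, and let $U_l$ be the span of the $\bv^*_{l,a}$ with $a\in A_l$. Take $m\ne l$ and $b\in A_m$. Differentiating $\bv^*_{m,b}(\be_i)=0$ gives
\[
\bv^*_{m,b}(\bv_{l,a+1})\,\bv^*_{l,a}(\be_i)=0.
\]
So $U_m$ annihilates the vectors
\begin{equation}\label{vectors}
\be_i,\qquad \bv_{l,a+1}\quad(a\notin A_l,\ a\le n-2).
\end{equation}
These are linearly independent: if $a_0$ is the least index outside $A_l$, then $\bv^*_{l,a_0}$ kills all of them except $\be_i$. There are $n-\#A_l$ of them if $n-1\notin A_l$, and one more otherwise.

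Hence $\#A_m\le\#A_l$. By symmetry the three sets have the same size $\alpha$, and $U_m$ is the full annihilator of \eqref{vectors}. This annihilator does not depend on $m\ne l$. Since there are three points, we conclude that $U_1=U_2=U_3$. In particular $U_l$ itself annihilates \eqref{vectors}, so $a\notin A_l$ implies $a+1\notin A_l$. Thus $A_l=\{0,\dots,\alpha-1\}$.

To bound $\alpha$, let $s_0,\dots,s_{n-1}$ be the entries of
\[
(\Xi_lg_l)^{-1}P\be_i=\diag(1,t_l,\dots,t_l^{n-1})\,C_l^{-1}\be_i.
\]
Clearly $t_l^\alpha\mid s_a$ for $a\ge\alpha$. For $a<\alpha$, \eqref{deriv} shows that $\partial_{l,a}$ kills $P\be_i$, and so $\partial_{l,a}s_{a+1}=-s_a$. By descending induction, $t_l^\alpha$ divides every $s_a$. Therefore $(t_1t_2t_3)^\alpha$ divides $P\be_i$, whose $i$-th entry is monic of degree $d_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gp}]
If $d$ is a rearrangement of $3\eta$, take all the $g_l$ equal to a suitable permutation matrix. Every $d\le3\eta$ is obtained from such a tuple by repeatedly transferring $1$ from a larger entry to a smaller one. It thus suffices to show that if $\cU_d\ne\emptyset$ and $d_i<d_{i'}$, then $\cU_{d'}\neq\emptyset$ for $d'=d+\be_i-\be_{i'}$.

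For $g\in\cU_d$, any $f\in\Lambda_g$ with $\deg f_a<d'_a$ for all $a$ is a constant multiple of $P\be_i$. It must vanish if $(P_1)_{i'i}\ne0$. So we need only show that $(P_1)_{i'i}$ is not identically zero.

Let $\alpha$ be as in Lemma~\ref{threshold}. The matrix $(t_1t_2t_3)^{n-1}\,{}^tP^{-1}$ is the basis \eqref{normal} for a lattice of the same kind, with degrees $3(n-1)-d$. For this lattice the roles of the $\bv_{l,a}$ and $\bv^*_{l,a}$ are exchanged, up to scalars, and their order is reversed. Applying the lemma to it gives $\alpha^*$ with $3\alpha^*\le3(n-1)-d_{i'}$, such that the $i'$-th entry of $\bv_{l,b}$ is nonzero for $b\le n-1-\alpha^*$.

Since $d_i<d_{i'}$, we have $\alpha+1\le n-1-\alpha^*$. By \eqref{deriv},
\[
\partial_{l,\alpha}(P_1)_{i'i}=(\bv_{l,\alpha+1})_{i'}\,\bv^*_{l,\alpha}(\be_i)\ne0.\qedhere
\]
\end{proof}

\section{Construction of crystalline lifts}\label{s5}
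Keep the notation of \S\ref{choose}, and fix data as in Proposition~\ref{comb}. Put
\[
\zeta_j=x_j-y_j=p\,w_ja_{j-1}-a_j.
\]
Taking totals in that proposition gives $|\zeta_j|=\sum_{\kappa\in\Sigma_j}|\mu_\kappa|$, where $\mu=\mu(\lambda)$. Twisting by a character, we may assume that these weights are non-negative. Choose $\varpi\in F$ with the same absolute value as $\pi$, together with an $N$-th root of it. Set $z=u/\varpi$ and $z_\kappa=\kappa(\pi)/\varpi\in\cO^\times$.

\subsection{The Hodge filtration}
Fix $j$, and omit it from the notation in this subsection, except in $\Sigma_j$ and $\kappa_j$.

\begin{lem}\label{three}
Let $|\delta|$, with $\delta\in\cO$, be the least distance between two of the $z_\kappa$, $\kappa\in\Sigma_j$. There are three embeddings in $\Sigma_j\setminus\{\kappa_j\}$ whose points $z_1,z_2,z_3$ are pairwise at distance $|\delta|$.
\end{lem}
\begin{proof}
Being at distance at most $|\delta|$ is an equivalence relation on $\Sigma_j$. Its classes are Galois conjugate, so they have a common size, which is at least $2$. The $z_\kappa$ are the roots of a polynomial which reduces to $z^e-b$ with $b\ne0$.

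If $p\nmid e$, there is a single class. If $p\mid e$, the size of a class divides the power of $p$ in $e$, so it is at least $3$. If there is a single class we use $e\ge4$; otherwise we choose a class not containing $\kappa_j$.
\end{proof}

Given filtrations of type $\mu_\kappa$ on $F^n$ for $\kappa\in\Sigma_j$, let $\cL$ be the $F[z^{\pm1}]$-module of rational vectors which are regular on $\mathbf G_m$ away from the $z_\kappa$, and which at $z_\kappa$ lie in
\[
\textstyle\sum_i(z-z_\kappa)^{-i}\,\mathrm{Fil}^i_\kappa\otimes F[[z-z_\kappa]].
\]

\begin{prop}\label{basis}
The filtrations can be chosen so that $\cL$ has a basis matrix $B$, with expansions $B=\sigma H^0$ at $0$ and $B=z^{-\zeta}H^\infty$ at $\infty$, with the following properties.
\begin{enumerate}
\item The coefficients of $H^0$ and $H^\infty$ lie in $\cO$.
\item Only terms $z^hE_{i'i}$ with $h+y_{i'}-y_i\ge0$ occur in $H^0$, and its diagonal entries have unit constant terms.
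\item Only terms $z^hE_{i'i}$ with $h+y_{i'}-y_i<0$ occur in $H^\infty-1$.
\end{enumerate}
\end{prop}
\begin{proof}
At the $e-3$ embeddings not chosen in Lemma~\ref{three}, take filtrations split by the standard basis. Their jumps are to be $\ell_0$ at $\kappa_j$, and $\ell_1,\dots,\ell_{e-4}$ at the others. Writing $\ell_\kappa$ for these jumps, let $\Delta(z)=\prod(z-z_\kappa)^{\ell_\kappa}$, a diagonal matrix.

Put $d(c)=3(n-1)-\beta(c)$. Then $d(c)\le3\eta$, and there is $m\in\Z^n$ with $d(c)\in m+\{0,1\}^n$ for all $c$. At $z_l$, take the filtration with jumps $\eta$ on the columns of $\Delta(z_1)^{-1}\delta^mg_l$, where $g_l\in\GL_n(\cO)$ is to be chosen. Set
\[
A_c=z^{\fl{\sigma y-c}}\Delta(z)\prod_{l=1}^3(z-z_l)^{n-1}.
\]

In the variable $z'=(z-z_1)/\delta$, the three points are integral, with distinct reductions. The lattice $\delta^{-m}A_c\cL\cap F[z']^n$ has the form $\Lambda_g$ of \S\ref{setup}, with
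\[
\Xi_l=z^{\fl{\sigma y-c}}\Delta(z)\Delta(z_1)^{-1}.
\]
This matrix is integral and invertible at each of the three points. Indeed, by the minimality of $|\delta|$, each $(z-z_\kappa)/(z_1-z_\kappa)$ lies in $\cO[z']$ and takes a unit value at $z_l$, and the same is true of $z$.

Apply Theorem~\ref{gp} over $\Fpbar$ for $c=y_1,\dots,y_n$. As $\GL_n^3$ is irreducible, we can choose $g$ whose reduction lies in all $n$ of the resulting open sets. The complementarity which defines these sets lifts to $\cO$. So for each of these $c$, the lattice has a basis $(z')^{d(c)}(1+\sum_{h\ge1}Q_h(z')^{-h})$ with $Q_h$ integral. Multiplying by $\delta^m$ on the left and by $\delta^{d(c)-m}$ on the right, we find that $A_c\cL$ contains the columns of the polynomial matrix
\[
P_c=(z-z_1)^{d(c)}\Bigl(1+\sum_{h\ge1}\delta^h\cdot\delta^{m-d(c)}Q_h\delta^{d(c)-m}\,(z-z_1)^{-h}\Bigr).
\]
This has coefficients in $\cO$, because $d(c)-m\in\{0,1\}^n$. Consequently the expansions of $A_c^{-1}P_c$ at $0$ and at $\infty$ lie respectively in
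\[
z^{-\fl{\sigma y-c}}M_n(\cO[[z]])\qquad\text{and}\qquad z^{-\fl{x-c}}\bigl(1+z^{-1}M_n(\cO[[z^{-1}]])\bigr).
\]

Let the $i$-th column of $B$ be the $i$-th column of $A_c^{-1}P_c$ for $c=y_i$. Since $\fl{x-c}=\zeta+\fl{y-c}$, the last display gives (1), (3) and the first assertion of (2).

The columns of $B$ lie in $\cL$, so $\det B\cdot\prod_{\kappa\in\Sigma_j}(z-z_\kappa)^{|\mu_\kappa|}$ is a Laurent polynomial. By what we have proved, it is regular at $0$ and takes the value $1$ at $\infty$. So it equals $1$, and $B$ is a basis. Finally $\det B(0)$ is then a unit, and up to sign it is the product of the constant terms of the diagonal entries of $H^0$.
\end{proof}

\subsection{A criterion for weak admissibility}
Let $D=\bigoplus D_j$ be an effective filtered $\varphi$-module over $K$ with coefficients in $F$. Kisin \cite[\S1.2]{Kisin} attaches to it a $\varphi$-module $\cM=\bigoplus\cM_j$ on the open unit disc. We use the following facts.
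\begin{itemize}
\item On $|u|<|\pi|^{1/p}$, $\cM_j$ is the modification of the constant bundle $D_j$ at the points $\kappa(\pi)$ given by the formula defining $\cL$. Its Frobenius is induced by that of $D$ and by $u\mapsto u^p$. The map $\varphi^*\cM\to\cM$ is an isomorphism on $|u|>|\pi|$.
\item $D$ is weakly admissible if and only if $\cM$ is \'etale over the Robba ring \cite[Thm.~1.3.8]{Kisin}.
\item In that case the \'etale model of $\cM$ over the bounded Robba ring, which is unique by \cite[Thm.~6.3.3]{Ked}, corresponds to the restriction to $\Gal_{K_\infty}$ of the crystalline representation $V$ attached to $D$ \cite[Prop.~2.1.5]{Kisin}.
\end{itemize}

Fix $R\in p^{\Q}$ with $|\pi|<R<|\pi|^{1/p}$. For matrices with index $j$, give $u^hE_{i'i}$ the degree $h+a_{j,i'}-a_{j,i}\in\frac1N\Z$. If $Y$ is a matrix of functions on the circle $|u|=R$, let $\|Y\|$ be the maximum of $|b|R^s$ over its terms $b\,u^hE_{i'i}$, where $s$ is the degree of the term. This norm is submultiplicative.

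The next lemma is a successive approximation of the kind used in \cite{Ked} and \cite{BL}.

\begin{lem}\label{etale}
Let $b_j\in\GL_n(\cO[u^{\pm1}])$ be Frobenius matrices which multiply degrees by $p$, when the basis vectors have degrees $a_{j,i}$. Suppose that $\cM$ has a basis on $R^p\le|u|\le R$ whose Frobenius matrices on $|u|=R$ are $(1+Y_j)b_j$, with $\|Y_j\|<1$. Then $D$ is weakly admissible, and $\overline V{}^{\mathrm{ss}}\simeq T(M)^{\mathrm{ss}}$, where $M$ is the graded module with matrices $\bar b_j$.
\end{lem}
\begin{proof}
Let $Y_j^+$ be the part of $Y_j$ of positive degree. It converges on the annulus, and $1+Y_j^+$ is invertible there. Changing basis by $1+Y_j^+$ replaces $1+Y_j$ by
\[
(1+Y_j^+)^{-1}(1+Y_j)\bigl(1+b_j\varphi(Y_{j-1}^+)b_j^{-1}\bigr).
\]
The map $Y\mapsto b_j\varphi(Y)b_j^{-1}$ multiplies degrees by $p$ and preserves integrality of coefficients. So the new $Y_j$ differs from $Y_j-Y_j^+$ by a matrix of norm at most $C\max_{j'}\|Y^+_{j'}\|$, where
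\[
C=\max\bigl(R^{(p-1)/N},\ \max\nolimits_{j'}\|Y_{j'}\|\bigr)<1.
\]
On iterating, the changes of basis converge on the annulus. We may therefore assume that $Y_j^+=0$.

Now $Y_j$ and $(1+Y_j)^{-1}-1$ converge on $R\le|u|<1$, and their coefficients lie in the maximal ideal of $\cO$. Put $X_j=(1+Y_j)b_j$. Applying $\varphi$ to our basis and multiplying by $X_j^{-1}$ gives a basis on $R\le|u|\le R^{1/p}$, which agrees with the old one on $|u|=R$. Repeating this, we extend the basis to $R^p\le|u|<1$, with Frobenius matrices $X_j$.

These matrices are invertible over the integral bounded Robba ring, so $\cM$ is \'etale. They reduce to $\bar b_j$, so $V$ has a $\Gal_{K_\infty}$-stable lattice with reduction $T(M)$. The last assertion follows from the Brauer--Nesbitt theorem and \S\ref{graded}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Necessity is Theorem~\ref{nec}. Conversely, suppose that $\rhobar|_{I_K}\simeq\tau(\lambda'+\nu,w)$ as in the theorem.

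\emph{Reduction to a primitive pair.} Consider the graded module with matrices $u^{\lambda'_j+\nu_j}w_j$. Let $\gM_j$ be the standard lattice, let $\gN_j=u^{\nu_j}\gM_j$, and let $\nabla$ act as $su^{-1}$ in degree $s$. The generators of $\gL_j$ have degrees in $p\Z_{(p)}$, so $\nabla$ preserves $\gL_j$. By Lemma~\ref{initial} and the transitivity of both orders, we may thus assume that $(\lambda'+\nu,w)$ is primitive. The constructions above then apply.

\emph{The filtered $\varphi$-module.} Let $D_j=F^n$, with the filtrations of Proposition~\ref{basis}. For arbitrary diagonal $t_j\in\GL_n(\cO)$, let $\varphi:D_{j-1}\to D_j$ have matrix
\[
t_j\,w_j\,\varpi^{(p-1)a_{j-1}}\sigma_{j-1}^{-1}.
\]
On $R^p\le|u|\le R$, the bundle $\cM_j$ has the basis $B_j(u/\varpi)\,\varpi^{a_j}$. For $*\in\{0,\infty\}$, put $G_j^*=\varpi^{-a_j}H_j^*(u/\varpi)\varpi^{a_j}$. Using $a_j+\zeta_j=p\,w_ja_{j-1}$, we find that the Frobenius matrices on $|u|=R$ are
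\[
X_j=(G_j^\infty)^{-1}\,t_j\,u^{\zeta_j}w_j\,\varphi(G^0_{j-1}).
\]

By Proposition~\ref{basis}, the part of $G_j^*$ of degree $s$ has coefficients in $\varpi^{-s}\cO$. Only degrees $s\le0$ occur in $G_j^\infty$, and only degrees $s\ge0$ in $G_j^0$. Let $U_j$ and $L_j$ be their respective parts of degree zero. Order the indices $i$ in each class of $a_{j,i}$ modulo $\Z$ by increasing $\epsilon_{j,i}$. Then $U_j$ is upper unitriangular, and $L_j$ is lower triangular with unit diagonal entries. Put
\[
b_j=U_j^{-1}\,t_j\,u^{\zeta_j}w_j\,\varphi(L_{j-1}).
\]
Then
\[
X_jb_j^{-1}=(U_j^{-1}G_j^\infty)^{-1}\cdot b_j\,\varphi(L_{j-1}^{-1}G^0_{j-1})\,b_j^{-1}.
\]
The terms of $U_j^{-1}G_j^\infty-1$ have norm at most $(R/|\varpi|)^s$ with $s<0$. Those of the second factor, other than $1$, have norm at most $(R^p/|\varpi|)^s$ with $s>0$. So Lemma~\ref{etale} applies.

We obtain a crystalline representation of Hodge type $\mu(\lambda)$ with semisimplified reduction $T(M)^{\mathrm{ss}}$, where $M$ has matrices $\bar b_j$. After enlarging $F$, it has a lattice whose reduction is semisimple. Since $a_j\equiv\theta_j\pmod{\Z^n}$, this reduction agrees with $\rhobar$ on $I_K$.

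\emph{Unramified twists.} Write $\rhobar=\rhobar_1\oplus\dots\oplus\rhobar_m$ with irreducible summands. Twisting the summands by unramified characters gives a family parameterized by $\mathbf G_m^m$, which contains every semisimple representation agreeing with $\rhobar$ on $I_K$. We claim that, as the $t_j$ vary, we have lifted a Zariski dense set of its members.

By \S\ref{graded}, it suffices to show that the coefficients of the characteristic polynomials of the return maps of $M$ are algebraically independent functions of the entries of the $\bar t_j$. Each return map is conjugate to a product $t^{(1)}C^{(1)}\cdots t^{(h)}C^{(h)}$. Here each $t^{(i)}$ is a diagonal block of some $\bar t_j$, and every entry of the $\bar t_j$ is used exactly once among all the return maps. Each $C^{(i)}$ is an invertible lower triangular matrix times an upper unitriangular one, so its leading principal minors are nonzero.

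Order the variables lexicographically, with the earlier entries of each block first. The trace of the return map on the $b$-th exterior power then has leading monomial $\prod_it^{(i)}_1\cdots t^{(i)}_b$. As $b$ and the return map vary, these monomials are multiplicatively independent. This proves the claim.

Finally, the representations with a crystalline lift of a given Hodge type are the $\Fpbar$-points of a closed substack of the Emerton--Gee stack \cite[Prop.~4.8.10, Thm.~4.8.12]{EG}. Our family defines a morphism from $\mathbf G_m^m$ to that stack \cite[\S5.3]{EG}. So every member of the family has such a lift, and in particular $\rhobar$ does.\qed

\section{Serre weights}\label{s6}
\subsection{Crystalline and explicit weights}
Every irreducible $\Fpbar$-representation of $\GL_n(k)$ has the form $F_{\lambda-\eta}$, of highest weight $(\lambda_j-\eta)_j$, for some $\lambda$ with gaps in $[1,p]$. Different choices of $\lambda$ for the same representation change the Hodge type by that of a crystalline character with trivial reduction.

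Up to the duality arising from our sign convention, $F_{\lambda-\eta}$ belongs to $W^\exists_{\mathrm{cris}}(\rhobar)$, respectively $W^\forall_{\mathrm{cris}}(\rhobar)$, if $\rhobar$ has a crystalline lift of type $\mu(\lambda)$ for some, respectively every, choice of the $\kappa_j$. It belongs to $W^{\mathrm{explicit}}(\rhobar)$ if $\rhobar|_{I_K}\simeq\tau(\lambda'+\nu,w)$ with $\lambda'_j\uparrow\lambda_j$ and $\nu_j\le(e-1)\eta$. For $e=1$ this is the set defined in \cite[\S6]{BGK}.

\begin{proof}[Proof of Corollary~\ref{cor}]
As $p\le(e-2)p$, Theorem~\ref{main} applies to every Serre weight. Its criterion involves neither the choice of the $\kappa_j$ nor anything about $\rhobar$ beyond its restriction to inertia.
\end{proof}

\begin{rem}
For every $K$, Theorem~\ref{nec} gives $W^\exists_{\mathrm{cris}}(\rhobar)\subseteq W^{\mathrm{explicit}}(\rhobar)$. This is a weight elimination theorem without genericity, in any global setting where modular weights are known to be crystalline weights. When $e\ge4$, Corollary~\ref{cor} shows that the crystalline lifts conjecture of \cite[\S5]{GHS} predicts exactly $W^{\mathrm{explicit}}(\rhobar)$ as the set of modular weights.
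\end{rem}

\begin{thebibliography}{LLLM23}
\bibitem[BA]{BA} P.~Boixeda Alvarez, \emph{Fix points and components of equivalued affine Springer fibers}, arXiv:1910.04780.
\bibitem[Bar]{Bar} R.~Bartlett, \emph{Cycles relations in the affine grassmannian and applications to Breuil--M\'ezard for $G$-crystalline representations}, arXiv:2305.06455.
\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BL22]{BL} J.~Bergdall and B.~Levin, \emph{Reductions of some two-dimensional crystalline representations via Kisin modules}, Int. Math. Res. Not. (2022).
\bibitem[BLL]{BLL} R.~Bartlett, B.~V. Le Hung and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.
\bibitem[CKM17]{CKM} R.~Chiriv\`\i, S.~Kumar and A.~Maffei, \emph{Components of $V(\rho)\otimes V(\rho)$}, Transform. Groups 22 (2017).
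\bibitem[CN22]{CN} M.~Chen and S.~Nie, \emph{Connectedness of Kisin varieties associated to absolutely irreducible Galois representations}, J. Reine Angew. Math. 785 (2022).
\bibitem[EG23]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.
\bibitem[Gao]{Gao} H.~Gao, \emph{Breuil--Kisin modules and integral $p$-adic Hodge theory}, arXiv:1905.08555.
\bibitem[GHS18]{GHS} T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).
\bibitem[GL]{GL} H.~Gao and T.~Liu, \emph{Integral Sen theory and integral Hodge filtration}, preprint, 2024.
\bibitem[GLS15]{GLS} T.~Gee, T.~Liu and D.~Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).
\bibitem[Ked05]{Ked} K.~S. Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
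\bibitem[Kis06]{Kisin} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253, 2006.
\bibitem[LLLM23]{LLLM1} D.~Le, B.~V. Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
\bibitem[LLLM]{LLLM2} D.~Le, B.~V. Le Hung, B.~Levin and S.~Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.
\bibitem[Sch08]{Schein} M.~Schein, \emph{Weights in Serre's conjecture for Hilbert modular forms: the ramified case}, Israel J. Math. 166 (2008).
\end{thebibliography}
\end{document}
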